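\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem*{theorem}{Theorem}
\newtheorem*{proposition}{Proposition}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}
\newcommand{\bC}{\mathbb{C}}\newcommand{\bD}{\mathbb{D}}\newcommand{\bE}{\mathbb{E}}
\newcommand{\bH}{\mathbb{H}}\newcommand{\bK}{\mathbb{K}}\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}\newcommand{\bR}{\mathbb{R}}\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cG}{\mathcal{G}}\newcommand{\cW}{\mathcal{W}}
\newcommand{\sT}{\mathsf{T}}\newcommand{\VW}{\mathsf{VW}}\newcommand{\Th}{\mathsf{Th}}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\ee}{\mathbf{e}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
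\DeclareMathOperator{\tot}{tot}\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Hilb}{Hilb}

\title{S-duality in every rank for surfaces with $p_g=q=0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S$ be any smooth complex projective surface with $H^1(\cO_S)=H^2(\cO_S)=0$, for instance a Dolgachev surface, a Barlow surface or a fake projective plane. We prove the S-duality conjecture of Vafa and Witten for $S$. In every rank, and for every first Chern class and generic polarization, the generating series of numerical semistable Vafa--Witten invariants is mock modular, and an explicit completion of it obeys the predicted transformation law. The proof does not compute the invariants. On a Lefschetz pencil, we identify highly twisted invariants with integrals of Kudla--Millson theta forms over families of spectral surfaces, and then remove the twist by a linear recurrence.
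\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

Let $S$ be a smooth complex projective surface with $H^1(\cO_S)=H^2(\cO_S)=0$. Write $K$ for its canonical class, $e=b_2+2$ for its Euler number, and $\Lambda\coloneqq H^2(S,\bZ)/\text{torsion}$, a unimodular lattice of signature $(1,b_2-1)$. A {\it Higgs sheaf} is a torsion-free sheaf $E$ with a map $\phi\colon E\to E\otimes K$, or equivalently a compactly supported pure $2$-dimensional sheaf on $\tot(K)$. Its class is
\[ \alpha=(r,c,\Delta),\qquad c=c_1(E)\in\Lambda,\qquad \Delta=c_2(E)-\frac{r-1}{2r}c^2. \]

Tanaka and Thomas \cite{TT1,TT2} count stable Higgs sheaves by localization with respect to the torus $\sT=\bC^\times$ which scales $\phi$. They proposed to treat strictly semistable sheaves by means of Joyce--Song pairs. Liu \cite{Liu} proved that this works, even for the K-theoretic refinement of \cite{Thomas}. We write $\VW_\alpha\in\bQ$ for the value at $t=1$ of his invariant, summed over the finitely many determinants of class $c$.

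Let $J$ be an ample real class with $J^2=1$. Call it {\it generic} if $J^\perp\cap\Lambda=0$. Then $\VW_\alpha$ takes the same value for all rational polarizations near $J$, and we put
\begin{equation}\label{eq:h}
\Omega_\alpha(J)\coloneqq(-1)^{(r-1)(c^2+1)}\VW_\alpha,\qquad
h_{r,c}(\tau;J)\coloneqq\sum_\Delta\Omega_{(r,c,\Delta)}(J)\,q^{\Delta-\frac{re}{24}}.
\end{equation}
Here $\ee(x)\coloneqq\exp(2\pi ix)$ and $q=\ee(\tau)$, and we set $y\coloneqq\operatorname{Im}\tau$. The series depends only on $c$ modulo $r\Lambda$.

\subsection{}\label{sec:def}

Vafa and Witten \cite{VW} predicted that $h_{r,c}$ becomes modular after non-holomorphic terms are added. We obtain these terms by averaging the wall-crossing formula over a Gaussian perturbation of the first Chern classes.

Fix positive integers $r_1,\dots,r_m$. For $d\in\bR^m$ and $\emptyset\ne I\subset\{1,\dots,m\}$ put $\mu_d(I)\coloneqq d_I/r_I$, where a subscript $I$ means the sum over $I$. Take the free associative algebra on $x_1,\dots,x_m$, modulo words with a repeated letter. There are unique elements $U_I(d,d')$, multilinear in $\{x_i\}_{i\in I}$, such that
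\begin{equation}\label{eq:U}
\prod_\mu\exp\Big(\sum_{\mu_d(\{i\})=\mu}x_i\Big)=\prod_\mu\exp\Big(\sum_{\mu_{d'}(I)=\mu}U_I(d,d')\Big),
\end{equation}
where both products are taken in order of decreasing $\mu$. They are Lie polynomials, by the Baker--Campbell--Hausdorff formula. Now consider the Lie algebra with basis $x_\gamma$, for $\gamma=(r,c)\in\bZ_{>0}\times\Lambda_\bR$, and bracket
\begin{equation}\label{eq:bracket}
[x_\gamma,x_{\gamma'}]=\langle\gamma,\gamma'\rangle x_{\gamma+\gamma'},\qquad \langle\gamma,\gamma'\rangle\coloneqq K\cdot(r'c-rc').
\end{equation}
Substituting $x_i=x_{\gamma_i}$ in $U_{\{1,\dots,m\}}(d,d')$ gives a multiple $u(\gamma_1,\dots,\gamma_m;d,d')$ of $x_{\gamma_1+\dots+\gamma_m}$.

\begin{definition}
Let $\xi_1,\dots,\xi_m$ be independent centered Gaussian variables with $\Var(\xi_i)=r_i/4\pi y$. For $J_0,J$ of square $1$ in the positive cone, put
\[ W(\gamma_\bullet;J_0,J)\coloneqq\bE\Big[u\big((r_1,c_1+\xi_1J),\dots,(r_m,c_m+\xi_mJ);\ c_\bullet\cdot J_0,\ c_\bullet\cdot J+\xi\big)\Big]. \]
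The {\it completion} of $h_{r,c}$ is
\begin{equation}\label{eq:completion}
\hat h_{r,c}(\tau;J)\coloneqq\sum_{m\ge1}\frac1{m!}\sum_{\gamma_1+\dots+\gamma_m=(r,c)}W(\gamma_\bullet;J,J)\,q^{-Q/2}\prod_{i=1}^mh_{r_i,c_i}(\tau;J),
\end{equation}
where $\gamma_i=(r_i,c_i)\in\bZ_{>0}\times\Lambda$, and $Q\coloneqq\sum r_iw_i^2$ with $w_i\coloneqq c_i/r_i-c/r$.
\end{definition}

The $m=1$ term is $h_{r,c}$. For $S=\bP^2$ and $(r,c)=(2,0)$, the other terms add up to
\[ \frac{3}{8\pi\sqrt y\,\eta^6}\sum_{k\in\bZ}q^{-k^2}\int_1^\infty x^{-3/2}\exp(-4\pi k^2yx)\,dx, \]
which is the correction term of Zagier \cite{Zagier} used in \cite{VW}.

\subsection{}

\begin{theorem}\label{thm:main}
Let $H^1(\cO_S)=H^2(\cO_S)=0$, let $r\ge1$, and let $J$ be generic. Then each $h_{r,c}(\tau;J)$ converges for $y\gg0$ and extends to a meromorphic function on the upper half plane. Its completion satisfies
\begin{align}
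\hat h_{r,c}(\tau+1;J)&=\ee\Big(-\frac{r-1}{2r}c^2-\frac{re}{24}\Big)\,\hat h_{r,c}(\tau;J),\label{eq:T}\\
\hat h_{r,c}(-1/\tau;J)&=\frac{(-1)^{r-1}}{r^{b_2/2}}\Big(\frac\tau i\Big)^{-e/2}\sum_{c'\in\Lambda/r\Lambda}\ee\Big(-\frac{c\cdot c'}r\Big)\,\hat h_{r,c'}(\tau;J).\label{eq:S}
\end{align}
\end{theorem}

Equation \eqref{eq:T} can be read off from the exponents of $q$. Equation \eqref{eq:S} is S-duality: for $c=0$, it exchanges the $\mathrm{SU}(r)$ partition function with the sum over 't~Hooft fluxes. Lemma~\ref{lem:flow} expresses $\partial\hat h_{r,c}/\partial\bar\tau$ through theta series and products of two completions of smaller rank. In this sense $h_{r,c}$ is a meromorphic mock modular form of depth at most $r-1$.

The theorem concerns the numerical invariants. We do not prove its analogue for $t\ne1$, and we do not decide whether poles in the upper half plane really occur.

\subsection{}

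For $\bP^2$, Theorem~\ref{thm:main} in rank $2$ follows from work of Klyachko, Yoshioka and Zagier \cite{Klyachko,Yoshioka,Zagier}, and Manschot \cite{Manschot} found the completion in rank $3$. G\"ottsche \cite{Goettsche} expressed the rank $2$ series of rational surfaces through indefinite theta functions. Alexandrov, Manschot and Pioline \cite{AMP} used string theory to predict completions in all ranks in terms of generalized error functions. Explicit formulas for del Pezzo and Hirzebruch surfaces are studied in \cite{Alexandrov,AC}. Our Gaussian averages are functions of the same kind, and \eqref{eq:completion} is modelled on these works, although we do not compare the formulas term by term. Manschot and Moore \cite{MM} give a physical treatment of rank $2$ on general four-manifolds. For the different case $p_g>0$, see \cite{AKL} and its references.

The computations for rational surfaces start from a polarization for which the moduli spaces are empty or explicit. No such polarization is known on a surface of general type. There the moduli spaces are obstructed, Higgs fields are non-zero, and the $\sT$-fixed loci include chains of sheaves of arbitrary ranks. Our proof treats all $S$ alike and evaluates none of these contributions.

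\subsection{}

The proof is by induction on $r$. We:
\begin{enumerate}
\item (\S\ref{sec:wc}, \S\ref{sec:completion}) show that the failure of \eqref{eq:S} is independent of $J$, and is multiplied by a theta function under a blow-up;
\item (\S\ref{sec:fibered}) pass to a Lefschetz pencil with fiber $F$, twist the Higgs field by $K+nF$, and show that the resulting series satisfy a linear recurrence in $n$ which can be run backwards;
\item (\S\ref{sec:spectral}--\S\ref{sec:twisted}) identify these series, for $n\gg0$, with integrals of a theta form over a family of spectral surfaces, whose singular members turn out not to contribute;
\item (\S\ref{sec:proof}) run the recurrence back to $n=0$, and return from the pencil to $S$.
\end{enumerate}

Step 1 rests on work of Behrend, Joyce--Song and Toda \cite{Behrend,JS,Toda}. Step 2 uses the degeneration method of \cite{LW,Kuhn} and the quasimap description of Higgs sheaves in \cite{Nesterov}; twisting by $F$ is a version of the shift operators of \cite{Okounkov}. The idea behind step 3, that the modularity of Noether--Lefschetz loci \cite{KM,Garcia} should explain S-duality, was used for K3 fibrations in \cite{GS} and is discussed in general in \cite{FT}. Sheshmani \cite{Sheshmani} has recently pursued it for hyperplane sections of the quintic threefold. It does not apply directly to our problem, since the linear systems $|iK|$ may be small or empty. Step 2 is what makes it available.

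\section{Wall-crossing and blow-ups}\label{sec:wc}

\subsection{}\label{sec:bogomolov}

In this subsection the surface is arbitrary, and $\phi$ takes values in any line bundle $L$. If $E$ has a filtration with factors of classes $(r_i,c_i,\Delta_i)$, then
\begin{equation}\label{eq:Delta}
\Delta=\sum\Delta_i-Q/2.
\end{equation}
When the factors have equal $J$-slopes, the $w_i$ lie in the negative definite space $J^\perp$, so $Q\le0$.

Fix an ample $H$. If $(E,\phi)$ is slope semistable for $H$, then $\mu_{\max}(E)-\mu_{\min}(E)\le(r-1)\max(L\cdot H,0)$. So these Higgs sheaves form a bounded family in each class, and Bogomolov's inequality gives $\Delta\ge-C_r$. A Higgs sheaf which is semistable for $J$ but not for $H$ is strictly semistable somewhere in between. By \eqref{eq:Delta} and induction on $r$, we may therefore take $C_r$ independent of $J$. It follows that, for a given class, only finitely many walls and decompositions occur along a compact segment of polarizations.

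\subsection{}

Virtual counts on $\tot(K)$ differ in general from weighted Euler characteristics \cite{TT2}. They can, however, be recovered from the weighted Euler characteristics of all the Hitchin fibers.

Let $B_r\coloneqq\bigoplus_{i=1}^rH^0(K^i)$ be the space of characteristic polynomials. Let $\mathsf{CF}_r$ be the space of $\sT$-invariant constructible functions $B_r\to\bQ$. Multiplication of polynomials gives finite maps $B_r\times B_{r'}\to B_{r+r'}$, and pushforward along them makes $\mathsf{CF}\coloneqq\bigoplus_{r\ge0}\mathsf{CF}_r$ a commutative ring.

\begin{lemma}\label{lem:Phi}
There is a ring homomorphism $\Phi\colon\mathsf{CF}\to\bQ$ with the following property. Let $N$ be a quasi-projective $\sT$-scheme with a symmetric perfect obstruction theory of the same $\sT$-weight as the Vafa--Witten theory, let $\nu_N$ be its Behrend function, and let $\chi\colon N\to B_r$ be proper and equivariant. Then
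\[ \int_{[N]^\vir}1=\Phi(\chi_*\nu_N), \]
where the integral is defined by localization.
\end{lemma}

\begin{proof}
The obstruction sheaf of $N$ is $\Omega_N$ twisted by a character of $\sT$. Let $f$ be an invariant constructible function on a smooth $\sT$-variety $A$. Its characteristic cycle is conic, so it stays invariant when the action on $T^*A$ is twisted by the same character. Intersecting it with the zero section gives a class $\mathsf c(f)$ in equivariant homology of degree $0$. This class is the homogenized equivariant Chern--Schwartz--MacPherson class of $f$ \cite[\S4]{AMSS}. In particular it commutes with proper pushforward and with exterior products. So $\Phi(f)\coloneqq\int_{B_r}\mathsf c(f)$ is a ring homomorphism.

Embed $N$ equivariantly in a smooth $A$. By \cite[\S4]{Behrend}, the obstruction cone in $T^*A$ is the characteristic cycle of $\nu_N$. Hence $[N]^\vir=\mathsf c(\nu_N)$, and we push this forward along $\chi$.
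\end{proof}

\subsection{}

Joyce and Song construct a Lie algebra homomorphism out of the motivic Hall Lie algebra of compactly supported sheaves on $\tot(K)$. They express the weighted Euler characteristics of spaces of pairs through the resulting invariants \cite[Theorems 5.14, 5.27 and \S6.7]{JS}. Their proofs integrate identities which hold separately for each pair of objects $(E_1,E_2)$. The characteristic polynomial of an extension is the product of those of its factors. So, if we integrate only along the fibers over $B_r$, both results hold with coefficients in $\mathsf{CF}$.

Now apply $\Phi$. Spaces of pairs are proper over $B_r$, so by Lemma~\ref{lem:Phi} their weighted Euler characteristics become the virtual counts of pairs. These are the values at $t=1$ of the refined counts \cite[Proposition 2.22]{Thomas}. The formula of \cite[Theorem 5.27]{JS} therefore becomes the $t=1$ case of the triangular system which defines $\VW_\alpha$ in \cite{Liu}. Hence $\Phi$ sends the Joyce--Song invariant of class $\alpha$ to $\VW_\alpha$.

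Rescale the generators of the Joyce--Song Lie algebra by $(-1)^{\chi_S(E,E)}=-(-1)^{(r-1)(c^2+1)}$. This removes the signs from its bracket, which becomes \eqref{eq:bracket}, and it produces the sign in \eqref{eq:h}. Call the resulting homomorphism $\Psi$.

Call $J$ {\it admissible} if $J^2=1$ and $J$ is ample, or is the pullback of an ample class under the blow-up of a point. For such $J$, define $\Omega_\alpha(J)$ by applying $\Psi$ to the logarithm of the Hall algebra element of {\it slope} semistable Higgs sheaves; see \cite{Toda} for the non-ample case. For generic $J$ this agrees with \eqref{eq:h}, because classes of equal slope then have vanishing bracket. Joyce's wall-crossing formula \cite[\S5]{Joyce}, in which all sums are finite by \S\ref{sec:bogomolov}, gives
\begin{equation}\label{eq:wc}
h_{r,c}(J)=\sum_{m\ge1}\frac1{m!}\sum_{\gamma_1+\dots+\gamma_m=(r,c)}u(\gamma_\bullet;c_\bullet\cdot J_0,c_\bullet\cdot J)\,q^{-Q/2}\prod_ih_{r_i,c_i}(J_0)
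\end{equation}
for all admissible $J_0$ and $J$.

\subsection{}

\begin{proposition}\label{prop:blowup}
Let $S'\to S$ be the blow-up of a point, with exceptional curve $C$, and let $J$ be ample on $S$. Then
\[ h^{S'}_{r,c+lC}(J)=\mathsf b_{r,l}\,h^S_{r,c}(J),\qquad \mathsf b_{r,l}\coloneqq\eta^{-r}\sum_{\substack{a\in\bZ^r\\ \sum a_i=l}}q^{\frac12\left(\sum a_i^2-l^2/r\right)}. \]
\end{proposition}

\begin{proof}
Toda \cite[Theorem 1.2]{Toda} proves this formula for the unweighted Euler characteristics of the Hitchin fiber over $0$. His proof consists of Hall algebra identities, to which an integration map is applied at the end. The identities compare semistable sheaves with perverse coherent sheaves, on $\tot(K_{S'})$ and on its flop along $C$, which contains $\tot(K_S)$. They modify objects only along the flopping curves. So they respect the maps to $B_r(S')=B_r(S)$, and we may apply $\Psi$ to them instead.\footnote{The Behrend function identities needed for perverse coherent sheaves are those of \cite[Theorem 2.6]{TodaHall}. Their proof uses a $(-1)$-shifted symplectic structure, which exists for compactly supported objects by \cite{BD}.}

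The resulting formula depends only on the Lie bracket and on the invariants of the semistable sheaves $\cO(k)^{\oplus m}$ on the two $(-1,-1)$-curves. After our rescaling, the bracket is the same as in the unweighted theory. Since $\chi_{S'}(\cO_C,\cO_C)=1$, the Joyce--Song invariants $1/m^2$ of these sheaves become $(-1)^{m-1}/m^2$, which are also their unweighted values. So the formula is unchanged.
\end{proof}

\section{The completion}\label{sec:completion}

\subsection{}

Let $\mathcal H$ be the set of classes of square $1$ in the positive cone of $\Lambda_\bR$. Each $J\in\mathcal H$ gives a positive definite norm $|v|_J^2\coloneqq2(v\cdot J)^2-v^2$. Put $|w|_J^2\coloneqq\sum r_i|w_i|_J^2$.

\begin{lemma}\label{lem:conv}
Fix the ranks $r_i$. Then $|W(\gamma_\bullet;J_0,J)q^{-Q/2}|$ is at most $\exp(-\epsilon y|w|_J^2)$ times a polynomial in $w$, $K\cdot J$ and $y^{-1/2}$. The constant $\epsilon>0$ is locally uniform in $(J_0,J)$, and is independent of $J$ if $J_0=J$. The same bound holds for the coefficients in \eqref{eq:wc}.
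\end{lemma}

\begin{proof}
On $\bR^m$ modulo the vector $(r_i)$, consider the inner product
\[ (d,d')\coloneqq\sum_i\frac{d_id_i'}{r_i}-\frac{(\sum d_i)(\sum d_i')}{r}. \]
Move along the segment from $d$ to $d'$, and refactorize \eqref{eq:U} at each wall. This writes $U_{\{1,\dots,m\}}(d,d')$ as a combination of Lie monomials in which each bracket joins two subsets $A,B$ whose slopes agree somewhere on the segment. For any such monomial,
\[ (d,d')=\sum_{\text{brackets}}\frac{r_Ar_B}{r_A+r_B}\big(\mu_d(A)-\mu_d(B)\big)\big(\mu_{d'}(A)-\mu_{d'}(B)\big)\le0. \]
So the integrand of $W$ is supported on the closed cone $(d,\,c_\bullet\cdot J+\xi)\le0$, where $d=c_\bullet\cdot J_0$. The product of $|q^{-Q/2}|$ with the Gaussian density is proportional to $\exp\pi y(Q-2(\xi,\xi))$. By homogeneity, it suffices to show that $Q-2(\xi,\xi)<0$ on this cone, away from the origin.

If $d=0$, then all $w_i$ lie in $J_0^\perp$ and this is clear. Otherwise write $c_\bullet=d\otimes v+c'_\bullet$ with $c'_\bullet$ orthogonal to $d$. Then $v\cdot J_0=1$, and $c'_\bullet$ contributes negatively to $Q$ because $c'_\bullet\cdot J_0=0$. If $v\cdot J\le0$, then $v^2<0$. If $v\cdot J>0$, then $(\xi,\xi)\ge(d,d)(v\cdot J)^2$ on the cone, while $v^2\le(v\cdot J)^2$. The inequality follows in both cases.
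\end{proof}

\subsection{}\label{sec:reference}

{\it Until the end of \S\ref{sec:limit}, fix $r$ and assume Theorem~\ref{thm:main} for all smaller ranks and all surfaces.} By Lemma~\ref{lem:conv}, the terms with $m\ge2$ in \eqref{eq:completion} and \eqref{eq:wc} are finite sums of convergent theta series times meromorphic functions. In particular $h_{r,c}(J)-h_{r,c}(J_0)$ is meromorphic. The $m=1$ term is for now only a formal series, but it cancels in the differences and derivatives which we take.

\begin{lemma}
For admissible $J_0$ and $J$,
\begin{equation}\label{eq:reference}
\hat h_{r,c}(J)=\sum_{m\ge1}\frac1{m!}\sum_{\gamma_1+\dots+\gamma_m=(r,c)}W(\gamma_\bullet;J_0,J)\,q^{-Q/2}\prod_ih_{r_i,c_i}(J_0).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:U}, $U(d_0,d')$ is obtained by substituting the $U_I(d_0,d)$ into $U(d,d')$ and summing over partitions into blocks $I$. Take $d_0=c_\bullet\cdot J_0$, $d=c_\bullet\cdot J$ and $d'=d+\xi$. A Lie monomial in $U_I(d_0,d)$ evaluates on the perturbed classes to the product, over its brackets, of
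\[ \langle\gamma_A,\gamma_B\rangle+(K\cdot J)\,\zeta_{A,B},\qquad\zeta_{A,B}\coloneqq r_B\xi_A-r_A\xi_B. \]
These $\zeta_{A,B}$ and the $\xi_I$ are independent and centered, and $\Var(\xi_I)=r_I/4\pi y$. So the $\zeta_{A,B}$ may be dropped from the expectation. What remains is the result of substituting \eqref{eq:wc} into \eqref{eq:completion}.
\end{proof}

We use \eqref{eq:reference} to define $\hat h_{r,c}(J)$ for all $J\in\mathcal H$. It is a smooth function of $J$.

\subsection{}

For two classes $\gamma_1,\gamma_2$, put $\kappa\coloneqq K\cdot J$, $\delta\coloneqq J\cdot(r_2c_1-r_1c_2)$, $\zeta\coloneqq r_2\xi_1-r_1\xi_2$, and
\[ \cW(\gamma_1,\gamma_2)\coloneqq-\tfrac12\,\bE\big[(\langle\gamma_1,\gamma_2\rangle+\kappa\zeta)\sgn(\delta+\zeta)\big]. \]

\begin{lemma}\label{lem:flow}
If $\partial$ is a derivative along $\mathcal H$, or is $\partial/\partial\bar\tau$, then
\begin{equation}\label{eq:flow}
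\partial\hat h_{r,c}=\frac12\sum_{\gamma_1+\gamma_2=(r,c)}\partial\cW(\gamma_1,\gamma_2)\,q^{-Q/2}\,\hat h_{r_1,c_1}\hat h_{r_2,c_2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\gamma_1,\dots,\gamma_m$ and $J_0$. Let $W_I$ be the coefficient $W$ for the classes indexed by $I$, viewed as a function of $d=c_\bullet\cdot J$, $\kappa$ and $y$. It is enough to show, for $I=\{1,\dots,m\}$, that
\[ \partial W_I=\sum_{I=A\sqcup B}\partial\cW(\gamma_A,\gamma_B)\,W_AW_B, \]
where the sum is over unordered partitions. Rescaling $\xi$ converts a change of $y$ into a change of $d$ and $\kappa$, so we need only vary these. If $\varrho$ is the density of $\zeta$ at $-\delta$, then
\[ \partial_\delta\cW=-(\langle\gamma_1,\gamma_2\rangle-\kappa\delta)\varrho,\qquad\partial_\kappa\cW=-\Var(\zeta)\varrho. \]

As a function of $d'$, the element $U_I(d_0,d')$ is locally constant off the hyperplanes $\mu_{d'}(A)=\mu_{d'}(B)$. It jumps by $-[U_A,U_B]$ when $\mu_{d'}(A)$ overtakes $\mu_{d'}(B)$. The values of $U_A$, $U_B$ and $\zeta_{A,B}$ are independent random variables. This proves the formula for derivatives in $d$.

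For $\kappa$, evaluate $U_I$ in the quantum torus $x_\gamma x_{\gamma'}=\exp(\hbar\langle\gamma,\gamma'\rangle/2)x_{\gamma+\gamma'}$, where it gives $\hbar^{m-1}u+O(\hbar^m)$. A word depends on $\kappa$ through the factor $\exp(\frac12\hbar\kappa\sum\rho_i\xi_i)$. Here $\rho_i$ is the total rank of the letters after $x_i$ minus that of the letters before it. Gaussian integration by parts turns $\partial_\kappa$ into the operator
\[ \frac{\hbar}{8\pi y}\sum_ir_i\rho_i\frac{\partial}{\partial\xi_i}. \]
Acting on the exponential, it gives a multiple of $\hbar^2\sum r_i\rho_i^2=\hbar^2(r^3-\sum r_i^3)/3$. This is the same for all words, so it does not affect the leading order in $\hbar$. Acting on the coefficient of the word, it gives delta functions on the hyperplanes above. The derivative of $\zeta_{A,B}$ in the direction $(r_i\rho_i)$ is $rr_Ar_B$ for words in $U_AU_B$, and is $-rr_Ar_B$ for words in $U_BU_A$. So each hyperplane contributes
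\[ -\frac{\hbar\,rr_Ar_B}{8\pi y}\,\varrho\;\bE[U_AU_B+U_BU_A]. \]
Its leading coefficient is $-\Var(\zeta_{A,B})\varrho\,W_AW_B$, as required.
\end{proof}

\subsection{}

\begin{proposition}\label{prop:independent}
For all $J,J'\in\mathcal H$, the difference $\hat h_{r,c}(J)-\hat h_{r,c}(J')$ satisfies \eqref{eq:S}.
\end{proposition}

\begin{proof}
By induction, the completions of smaller rank satisfy \eqref{eq:S} for all $J\in\mathcal H$. We check that the right hand side of \eqref{eq:flow} satisfies it, for the derivative in a direction $\dot J\in J^\perp$.

Fix $r_1,r_2$. Put $k=r_1r_2/r$ and $w=c_1/r_1-c_2/r_2$, so that $Q=kw^2$. Let $K_\perp$ be the projection of $K$ to $J^\perp$. By the formulas for $\partial_\delta\cW$ and $\partial_\kappa\cW$, the function $\partial\cW\,q^{-Q/2}$ is a constant multiple of
\[ \psi_\tau(w)=\sqrt y\,\Big((K_\perp\cdot w)(\dot J\cdot w)+\frac{K\cdot\dot J}{4\pi ky}\Big)\exp\big(-2\pi ky(J\cdot w)^2\big)\,q^{-kw^2/2}. \]
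This is the Siegel theta kernel attached to a quadratic polynomial on $J^\perp$. So, as in \cite[\S\S3--4]{Borcherds}, the unitary Fourier transform of $\psi_{-1/\tau}$ for the pairing $k\,w\cdot w'$ is $-(\tau/i)^{e/2}\psi_\tau$.

Now apply \eqref{eq:S} to the two factors $\hat h_{r_i,c_i}$, use the identity
\[ \frac{c_1\cdot c_1'}{r_1}+\frac{c_2\cdot c_2'}{r_2}=\frac{c\cdot c'}r+k\,w\cdot w', \]
and apply Poisson summation in $c_1$. The factors which appear are
\[ -(-1)^{r_1-1}(-1)^{r_2-1}=(-1)^{r-1},\qquad\Big(\frac k{r_1r_2}\Big)^{b_2/2}=r^{-b_2/2},\qquad\Big(\frac\tau i\Big)^{e/2-e}. \]
These are the factors in \eqref{eq:S}.
\end{proof}

\subsection{}

\begin{lemma}\label{lem:blowup-hat}
Proposition~\ref{prop:blowup} remains true with $\hat h$ in place of $h$.
\end{lemma}

\begin{proof}
Substitute Proposition~\ref{prop:blowup} into \eqref{eq:completion} on $S'$. The classes $c_i+l_iC$ and the factors $\mathsf b_{r_i,l_i}$ combine into a sum over $a\in\bZ^r$ with $\sum a_j=l$, whose block sums are the $l_i$. Each $a$ has the same weight as in $\mathsf b_{r,l}$. The Lie polynomial $U$ does not depend on $a$, since $J\cdot C=0$. In each Lie monomial, the factor for a bracket changes by $-(r_Bl_A-r_Al_B)$. This averages to zero under permutations of the coordinates of $a$ which belong to $A\cup B$. Averaging in this way from the innermost brackets outwards removes all of these changes.
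\end{proof}

\section{Fibered surfaces}\label{sec:fibered}

\subsection{}\label{sec:pencil}

From now on $r\ge2$. Choose a very ample class $H\in r\Lambda$ with $H^2\ge3$, and a Lefschetz pencil in it whose members are irreducible of genus $g\ge3$. Let $f\colon Y\to\bP^1$ be the blow-up of its base points, with exceptional curves $C_j$ and fiber class $F=H-\sum C_j$. Until \S\ref{sec:final}, the symbols $K,\Lambda,e,b_2$ refer to $Y$. Call $c\in\Lambda$ {\it coprime} if $c\cdot F$ is prime to $r$.

Fix a generic ample $J_0$ on $Y$, and let $J_s\in\mathcal H$ be proportional to $s^2F+J_0$. There is $\epsilon>0$ such that, for $s\ge1$,
\begin{equation}\label{eq:norms}
|v|^2_{J_s}\ge\epsilon\big(s^{-2}|v|^2_{J_0}+s^2(v\cdot F)^2\big).
\end{equation}
On a wall for a coprime class, some $w_i\cdot F$ is non-zero, and $|w|^2_{J_s}=-Q$ is bounded by \S\ref{sec:bogomolov}. So there are no walls for $s\gg0$. In this last chamber, a Higgs sheaf is semistable exactly when its restriction to the generic fiber is stable. This holds for Higgs fields with values in any line bundle.

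\subsection{}\label{sec:limit}

For coprime $c$, let $h_{r,c}(F)$ be the coefficientwise limit of $h_{r,c}(J_s)$ as $s\to\infty$.

\begin{lemma}\label{lem:limit}
The series $h_{r,c}(F)-h_{r,c}(J_0)$ converges and extends meromorphically, and $\hat h_{r,c}(J_s)-h_{r,c}(F)\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
We work locally uniformly in $\tau$, away from the poles of the series of smaller rank. By \eqref{eq:norms}, the theta series in \eqref{eq:flow} and \eqref{eq:completion} grow at most polynomially in $s$. Induction on the rank, using first \eqref{eq:flow} and then \eqref{eq:completion}, shows the same for $\hat h_{r',c'}(J_s)$ and $h_{r',c'}(J_s)$ with $r'<r$.

For coprime $c$, every decomposition has some $w_i\cdot F\neq0$, so these theta series decay like $\exp(-\epsilon's^2)$. Thus $\hat h_{r,c}(J_s)-h_{r,c}(J_s)\to0$, and $\hat h_{r,c}(J_s)-h_{r,c}(J_0)$ has a limit by \eqref{eq:flow}. So the meromorphic functions $h_{r,c}(J_s)-h_{r,c}(J_0)$ converge. By \eqref{eq:wc}, their poles lie in a fixed discrete set and have orders bounded independently of $s$. The limit is therefore meromorphic, and its Fourier coefficients are the limits of theirs.
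\end{proof}

\subsection{}

For $n\ge0$ let $L\coloneqq K+nF$. For coprime $c$, let $N_n(c,\Delta)$ be the moduli space of pairs $(E,\phi\colon E\to E\otimes L)$ with $\operatorname{tr}\phi=0$ which are stable on the generic fiber. It is proper over
\[ B\coloneqq\bigoplus_{i=2}^rH^0(L^i), \]
and has a perfect obstruction theory with virtual tangent space
\begin{equation}\label{eq:Tvir}
R\Hom(E,E\otimes L)_0\otimes\mathfrak t-R\Hom(E,E)_0.
\end{equation}
Here $\mathfrak t$ is the weight of $\phi$ and the subscript means trace-free part. For $n=0$ this is the theory of \cite{TT1}. For $n>0$ it is the theory of sheaves on $\tot(L)$, with the summand $R\Gamma(L)$ for the trace of $\phi$ removed. It is perfect because $\Ext^3$ is dual to the space of Higgs maps $E\to E(-nF)$, which is zero. Setting the equivariant parameter to $1$, define
\[ Z_{n,c}\coloneqq(-1)^{(r-1)(c^2+1)}\,\eta^{r^2nK\cdot F}\sum_\Delta q^{\Delta-\frac{r}{24}(e+nK\cdot F)}\int_{[N_n(c,\Delta)]^\vir}1. \]
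Then $Z_{0,c}=h_{r,c}(F)$. We take $n$ divisible by $24r$ from now on.

\begin{proposition}\label{prop:large}
For $n\gg0$, there is a vector of weakly holomorphic modular forms, indexed by $\Lambda/r\Lambda$ and satisfying \eqref{eq:S}, whose coprime entries are the $Z_{n,c}$.
\end{proposition}

This is proved in \S\ref{sec:spectral}--\S\ref{sec:twisted}. The rest of this section relates different values of $n$.

\subsection{}\label{sec:chains}

A $\sT$-fixed point of $N_n$ is a sum $E=\bigoplus_{i\ge0}E_i$, with $E_0\ne0$ and $\phi\colon E_i\to E_{i+1}\otimes L$. Replacing $E_i$ by $E_i(inF)$ turns it into a {\it chain}, meaning a sequence of maps $E_i\to E_{i+1}\otimes K$. So the fixed loci do not depend on $n$. The {\it type} $\mathbf t$ of a chain is the list of ranks and fiber degrees of the $E_i$. Only finitely many types occur.

Let $\mathsf C_{\mathbf t}(\Delta)$ be the projective moduli space of generically stable chains of type $\mathbf t$ and discriminant $\Delta$, with $c_1\in c+\bZ F$, up to tensoring by $\cO(F)$. Write $G_w$ for the $\sT$-weight $w$ part of $R\mathcal{H}om(E,E\otimes K)_0\otimes\mathfrak t-R\mathcal{H}om(E,E)_0$, computed from the chain. The weight $w$ part of \eqref{eq:Tvir} is then
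\[ R\Gamma\big(G_w(-wnF)\big)=R\Gamma(G_w)-wn\,R\Gamma(G_w|_F), \]
up to a trivial bundle of weight $1$. The fixed part does not depend on $n$, so neither does the virtual class of the fixed locus \cite{Siebert}. The inverse Euler class of the virtual normal bundle is multiplied by $\mathsf s^n$, where
\[ \mathsf s\coloneqq\prod_{w\ne0}\mathsf e\big(R\Gamma(G_w|_F)\big)^w \]
is an invertible class which depends only on the restriction of the chain to one fiber. Finally, by \eqref{eq:Delta}, the replacement changes $\Delta$ by $n$ times a number which depends only on $\mathbf t$.

Let $\bK$ be the field of Puiseux series in $q$. For $x\in\bQ[\mathsf s^{\pm1}]$, put
\[ \langle x\rangle_{\mathbf t}\coloneqq\sum_\Delta q^\Delta\int_{[\mathsf C_{\mathbf t}(\Delta)]^\vir}\frac x{\mathsf e(N^\vir)}\in\bK, \]
using the virtual normal bundle for $n=0$. We have shown that there are $g_{\mathbf t}\in\bK^\times$ with
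\begin{equation}\label{eq:Zsum}
\sum_{k\bmod r}Z_{n,c+kF}=\pm q^{-re/24}\sum_{\mathbf t}g_{\mathbf t}^n\,\langle\mathsf s^n\rangle_{\mathbf t}.
\end{equation}

\subsection{}

\begin{lemma}\label{lem:rank}
The matrix $\big(\langle\mathsf s^{i+j}\rangle_{\mathbf t}\big)_{i,j\in\bZ}$ has finite rank over $\bK$.
\end{lemma}

\begin{proof}
Let $\Sigma=f^{-1}(o)$ be a smooth fiber. Let $M$ be the moduli space of stable chains of type $\mathbf t$ on $\Sigma$. It is smooth and projective, being a union of $\sT$-fixed components of a coprime moduli space of Higgs bundles.

Deform $\bP^1$ to the normal cone of $o$, and pull back $Y$ and $K$. This degenerates $Y$ to $Y\cup_\Sigma(\Sigma\times\bP^1)$. Allow {\it expansions}, in which a string of rational curves is inserted at the node of the base. Consider chains which are flat over the expanded base curve, and stable over its nodes and generic points. We take them up to line bundles from the base, and require that they be non-constant on each inserted component. This is the moduli problem of \cite{Kuhn} with chains in place of sheaves; compare also \cite{Nesterov}. Three points depend on the kind of object, and we check them.

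{\it Boundedness.} The discriminant is additive over components. On $\Sigma\times\bP^1$, an elementary modification along the destabilizing quotient on a fiber lowers $\Delta$. Finitely many of these produce a morphism $\bP^1\to M$, for which $\Delta$ is a positive multiple of the degree of the ample determinant line bundle. So each inserted component has $\Delta\ge1/2r$. Hence their number is bounded, and \S\ref{sec:bogomolov} and \S\ref{sec:pencil} bound the chain on each component.

{\it Properness.} Take a family over the generic point of a discrete valuation ring. It defines a rational section of the relative moduli space of stable chains, which is projective over the regular values of $f$. After base change, choose an expansion on which this section is regular at the nodes, and on which the closure of the unstable points avoids the nodes. The universal chain then extends the family over the complement of finitely many fibers, which have codimension two in the total space. Its direct image across these fibers is flat over the valuation ring, and has torsion-free special fiber. It is the only extension with these properties. Contracting the constant components gives the unique limit.

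{\it Perfectness.} Deformations are governed by the cocone of
\[ \bigoplus_iR\Hom(E_i,E_i)\to\bigoplus_iR\Hom(E_i,E_{i+1}\otimes K). \]
Its $H^0$ consists of scalars. By Serre duality, its $H^3$ is dual to a space of maps which restrict, on a general fiber of each component, to endomorphisms of non-zero $\sT$-weight of a stable Higgs bundle. These vanish.

The splitting of the virtual class along the diagonal of $M$ now follows as in \cite{LW,Kuhn}. The virtual normal bundle splits too, by the normalization sequence $R\Hom=R\Hom_Y+R\Hom_{\Sigma\times\bP^1}-R\Hom_\Sigma$. Insert $\mathsf s^i$ on a fiber which specializes into $Y$, and $\mathsf s^j$ on a fiber which specializes into $\Sigma\times\bP^1$. We obtain
\[ \langle\mathsf s^{i+j}\rangle_{\mathbf t}=\int_Mv_i\cup v'_j, \]
where $v_i,v_j'\in H^*(M,\bQ)\otimes\bK$ depend only on $i$ and on $j$ respectively.
\end{proof}

\subsection{}

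Call a sequence in $\bK$ {\it reversible} if it satisfies a linear recurrence with constant coefficients in $\bK$, whose first and last coefficients are non-zero. A reversible sequence which is eventually zero is identically zero.

\begin{corollary}\label{cor:recurrence}
For coprime $c$, the sequence $Z_{n,c}$, for $n=0,24r,48r,\dots$, is reversible.
\end{corollary}

\begin{proof}
A linear relation among the columns in Lemma~\ref{lem:rank} is a recurrence for $\langle\mathsf s^n\rangle_{\mathbf t}$ which holds for all $n\in\bZ$. So this sequence is reversible. Reversibility is preserved by sums, by multiplication with geometric sequences, by passing to arithmetic progressions, and by automorphisms of $\bK$. Hence \eqref{eq:Zsum} is reversible. Its $r$ summands are eigenvectors for the automorphism $\tau\mapsto\tau+1$. Their eigenvalues are independent of $n$, and are distinct because $c$ is coprime. So each summand is reversible.
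\end{proof}

\section{Spectral surfaces}\label{sec:spectral}

\subsection{}

Take $n$ so large that $L$ is ample and globally generated. Let $\pi\colon X=\tot(L)\to Y$, with tautological section $z$. A point of $B$ is a divisor
\[ D=\{z^r+a_2z^{r-2}+\dots+a_r=0\}\subset X, \]
and the general one is smooth. For any $D=\sum m_jD_j$, write $\tilde D=\bigsqcup\tilde D_j$ for a resolution of its reduced components, and $p_g(\tilde D)\coloneqq h^0(K_{\tilde D})$. Put
\[ p\coloneqq h^2(\cO_D)=\sum_{i=1}^{r-1}h^0(K+iL),\qquad\rho\coloneqq(r^2-1)(g-1). \]
Let $C$ be a union of $n$ distinct fibers of $f$. By Kodaira vanishing, restriction $B\to\bigoplus_{i\ge2}H^0(L^i|_C)$ is surjective. Its kernel has dimension $p$, and each fiber contributes $\rho$ dimensions to its target. So $\dim B=p+n\rho$.

\begin{lemma}\label{lem:dimension}
Let $Z\subset B$ be an irreducible locally closed set of singular divisors, on which $p_g(\tilde D)$ is constant. Then $\dim Z<n\rho+p_g(\tilde D)$.
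\end{lemma}

\begin{proof}
We first show that an irreducible subvariety $Z'\subset Z$, whose members all have the same restriction to $C$, has $\dim Z'\le p_g(\tilde D)$. After passing to an \'etale open of $Z'$, there is a smooth family of resolutions $\tilde{\mathcal D}\to Z'$, with a map $\nu\colon\tilde{\mathcal D}\to X$. Since $K_X=-\pi^*C$, there is a $3$-form $\Omega$ on $X$ with simple poles along $\pi^{-1}(C)$ and no zeros.

We claim that $\nu^*\Omega$ is holomorphic. A divisor in $\tilde{\mathcal D}$ lying over $C$ maps into the fixed curve $D\cap\pi^{-1}(C)$. Near a general point of its image, choose coordinates $x_1,x_2,x_3$ on $X$ such that $\pi^{-1}(C)\subset\{x_1x_2=0\}$ and $x_3$ vanishes on the image. Then $\Omega$ is $x_3$ times a logarithmic form. The pullback of a logarithmic form has at most a simple pole, so the claim follows.

Contracting $\nu^*\Omega$ with a tangent vector to $Z'$ gives a holomorphic $2$-form on $\tilde D$. This form vanishes only if no component of $D$ moves to first order, that is, only if the vector is zero. So $\dim Z'\le p_g(\tilde D)$.

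It remains to make the inequality strict by a good choice of $C$. If the general $D\in Z$ has only $A_k$ singularities, then $p_g(\tilde D)=p$, and $\dim Z<\dim B$ is enough. If the general $D$ has singular general fiber over $\bP^1$, then $Z$ does not dominate the $n\rho$-dimensional target of restriction, and we are done again.

Otherwise there is a point $o\in\bP^1$ such that the set $Z_o$ of $D\in Z$ with a singularity over $o$ which is not of type $A_k$ has codimension at most one in $Z$. We may assume that $Z_o$ is dense if $f^{-1}(o)$ is nodal. Choose $C$ to contain $f^{-1}(o)$. If this fiber is nodal, then the spectral curves over it which come from $Z_o$ are not general, and this suffices. If it is smooth, then these curves have a singularity other than a node, and it suffices to show that such curves have codimension at least two.

Let $\mathsf f$ be the equation of the curve, and fix $a_2,\dots,a_{r-1}$. Singular points lie on the curve $\partial_z\mathsf f=0$, which does not depend on $a_r$. For general $a_2,\dots,a_{r-1}$ this curve is reduced, so $\partial_z^2\mathsf f$ vanishes at only finitely many of its points. Since $g\ge3$, the $2$-jet of $a_r$ at any point is arbitrary. So a non-nodal singularity imposes at least two conditions on $a_r$ at these finitely many points, and three conditions at each of the others. For special $a_2,\dots,a_{r-1}$, a singularity still imposes one condition on $a_r$, by Bertini's theorem. The codimension is therefore at least two.
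\end{proof}

\subsection{}\label{sec:slice}

Let $P\coloneqq\bP^p$. A general section of $\bigoplus_{i\ge2}H^0(L^i)\otimes\cO_P(i)$ gives a map $P\to[B/\sT]$, and a family of divisors $D_b\subset X_b\cong X$ for $b\in P$. Let $P^\circ$ be the locus where $D_b$ is smooth. A general section meets the $\sT$-invariant strata of $B$ in the expected dimension. So Lemma~\ref{lem:dimension} gives
\begin{equation}\label{eq:strict}
\dim Z<p_g(\tilde D_b)\qquad\text{for irreducible }Z\subset P\setminus P^\circ\text{ and general }b\in Z.
\end{equation}

Let $V\to P$ be the rank $p$ vector bundle with fibers $H^2(\cO_{D_b})=\bigoplus_{i=1}^{r-1}H^2(L^{-i})z^i$. Its fiber $V_b$ surjects onto $H^2(\cO_{\tilde D_b})$. Define
\[ \Xi\coloneqq\big\{(b,\beta)\in V:\ b\notin P^\circ,\ \beta|_{\tilde D_b}\text{ is the $(0,2)$-part of a class in }H^2(\tilde D_b,\bQ)\big\}. \]
Over a stratum $Z$, each rational class contributes a set of dimension $\dim Z+p-p_g(\tilde D_b)$. So by \eqref{eq:strict},
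\begin{equation}\label{eq:small}
\Xi\text{ is a countable union of complex submanifolds of $V$ of dimension}<p.
\end{equation}

We will use two standard facts from mixed Hodge theory. Pullback identifies $F^2H^2(D_b,\bC)$ with $H^0(K_{\tilde D_b})$. A class $\sigma\in H^2(D_b,\bC)$ extends to a flat family of classes on the nearby fibers, and the image $\sigma^{0,2}$ of this family is a holomorphic section of $V$ near $b$.

\section{A theta integral}\label{sec:theta}

\subsection{}

Over $P^\circ$, let $\bH\subset H^2(D_b,\bR)$ be the orthogonal complement of $\pi^*H^2(Y,\bR)$. It is a polarized variation of Hodge structure with $\bH^{0,2}=V$, and we write $\|\cdot\|$ for its Hodge norm. A smooth $D_b$ has $b_1=0$, so $\bH$ has rank $e(D)-e$.

The surface $D_b$ deforms to a cyclic cover branched along an ample curve. So $\pi_*\colon H^2(D_b,\bZ)\to\Lambda$ is surjective \cite{Cornalba}. It follows that the projections to $\bH$ of the integral classes with pushforward $u$ form a coset $\bH_u$ of the integral lattice in $\bH$, and that $u\mapsto\bH_u$ identifies $\Lambda/r\Lambda$ with the discriminant group. Let
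\[ \Gamma_{u,k}\coloneqq\{(b,\lambda):b\in P^\circ,\ \lambda\in\bH_u,\ \lambda^2=-2k\}. \]
This is a covering space of $P^\circ$, and it maps holomorphically to $V$ by $\lambda\mapsto\lambda^{0,2}$.

Let $\Th$ be the Mathai--Quillen Thom form of $V|_{P^\circ}$, for the Hodge metric and its Chern connection. With the appropriate scaling of its Gaussian, the $2p$-form
\[ \Theta_u(\tau)\coloneqq\sum_{\lambda\in\bH_u}q^{-\lambda^2/2}\,\big(\sqrt y\,\lambda^{0,2}\big)^*\Th \]
is the pullback of the Kudla--Millson theta form under the period map \cite{Garcia,Branchereau}. So at each point of $P^\circ$ it transforms with weight $(e(D)-e)/2$ under the Weil representation \cite{KM}. In particular,
\begin{equation}\label{eq:KM}
\Theta_u(-1/\tau)=\frac{(-1)^p}{r^{b_2/2}}\Big(\frac\tau i\Big)^{(e(D)-e)/2}\sum_{u'\in\Lambda/r\Lambda}\ee\Big(-\frac{u\cdot u'}r\Big)\Theta_{u'}(\tau).
\end{equation}
We will integrate $\Theta_u$ over the non-compact space $P^\circ$.

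\subsection{}

Let $\Xi_{u,k}\subset V$ be the set of limits $(b,\beta)$, with $b\notin P^\circ$, of sequences $(b_i,\beta_i)\in V$ for which there are $(b_i,\lambda_i)\in\Gamma_{u,k}$ with $\|\lambda_i^{0,2}-\beta_i\|\to0$. It is a closed set.

\begin{lemma}\label{lem:boundary}
$\Xi_{u,k}\subset\Xi$.
\end{lemma}

\begin{proof}
Write $D_b=\sum m_jD_j$. We first show that, whenever $(b_i,\beta_i)\to(b,\beta)$ with $b_i\in P^\circ$,
\begin{equation}\label{eq:fatou}
\limsup\|\beta_i\|^2\le\sum_jm_j\big\|\beta|_{\tilde D_j}\big\|^2.
\end{equation}
Represent the $\beta_i$ by a convergent sequence of $(0,2)$-forms on $X$. Choose holomorphic $2$-forms $\omega_i$ on $D_{b_i}$ of norm $1$ with $\int\omega_i\wedge\beta_i=\|\beta_i\|$. The currents $\omega_i\wedge[D_{b_i}]$ have a convergent subsequence. The limit $T$ is $\bar\partial$-closed, and satisfies $|T(\psi)|^2\le\sum m_j\int_{D_j}\bar\psi\wedge\psi$ for all $(0,2)$-forms $\psi$. So $T=\sum m_j\omega'_j\wedge[D_j]$, where the $\omega'_j$ are holomorphic on the smooth locus and $\sum m_j\|\omega'_j\|^2\le1$. Square-integrable holomorphic $2$-forms extend to $\tilde D_j$, and \eqref{eq:fatou} follows.

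Now take $(b_i,\lambda_i)$ as in the definition of $\Xi_{u,k}$. For real $\sigma\in\bH$ we have $\|\sigma\|^2=4\|\sigma^{0,2}\|^2-\sigma^2$. By \eqref{eq:fatou}, the $\lambda_i$ have bounded norm, and so does the projection to $\bH$ of any class $\sigma\in H^2(D_b,\bR)$. After passing to a subsequence, the rational functional $\sigma\mapsto\lambda_i\cdot\sigma$ on $H^2(D_b,\bQ)$ is therefore independent of $i$.

If $\sigma$ pulls back to zero on $\tilde D_b$, then $\sigma\in\bH$, $\sigma^2=0$ and $\|\sigma^{0,2}\|\to0$. So $\|\sigma\|\to0$, and the functional kills $\sigma$. Hence the functional is given by pairing with a class $\lambda\in H^2(\tilde D_b,\bQ)$, for the pairing weighted by the $m_j$.

Let $\omega\in F^2H^2(D_b,\bC)$. It lies in $\bH_\bC$, and on $D_{b_i}$ we have
\[ \|\omega^{1,1}\|^2=\|\omega^{2,0}\|^2+\|\omega^{0,2}\|^2-\omega\cdot\bar\omega. \]
By \eqref{eq:fatou}, applied to $\omega$ and $\bar\omega$, we get $\|\omega^{0,2}\|\to0$ and $\limsup\|\omega^{2,0}\|^2\le\omega\cdot\bar\omega$. So $\|\omega^{1,1}\|\to0$ as well.

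Finally, choose $\sigma\in H^2(D_b,\bR)$ such that $\sigma^{0,2}$ and $\beta$ agree on $\tilde D_b$. Then $\|(\lambda_i-\sigma)^{0,2}\|\to0$ by \eqref{eq:fatou}, so $(\lambda_i-\sigma)\cdot\omega\to0$. Thus $\lambda-\sigma$ is orthogonal to $H^0(K_{\tilde D_b})$. This says that $\beta|_{\tilde D_b}=\lambda^{0,2}$.
\end{proof}

\subsection{}

Choose a smooth compactification of $P^\circ$ over $P$, with normal crossing boundary. Cover it by finitely many polydiscs, and pass to finite covers of them on which the monodromy is unipotent. Let $s_1\cdots s_l=0$ be the boundary in such a chart. The Hodge bundles have canonical extensions $\bar H^{i,j}$, with a Higgs field
\[ \theta\colon\bar H^{1,1}\to\bar H^{0,2}\otimes\Omega^1(\log). \]
Put $\ell\coloneqq-\log|s_1\cdots s_l|$. By \cite{CKS}, the Hodge norms of holomorphic frames of the $\bar H^{i,j}$ are bounded by a power of $\ell$. So are those of flat frames on a fundamental domain, and those of the dual frames.

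\begin{lemma}\label{lem:decay}
Let $v_1,\dots,v_k$ be holomorphic sections of $\bar H^{1,1}$, and let $\epsilon_1,\dots,\epsilon_{p-k}$ be pullbacks of local holomorphic $1$-forms on $P$. Then
\[ \theta(v_1)\wedge\dots\wedge\theta(v_k)\wedge\epsilon_1\wedge\dots\wedge\epsilon_{p-k}\in\textstyle\bigwedge^k\bar H^{0,2}\otimes\Omega^p(\log) \]
is divisible by $s_1\cdots s_l$.
\end{lemma}

\begin{proof}
We work near a general point of a boundary divisor $\{s=0\}$, with image $Z\subset P$. Let $p_1\coloneqq p_g(\tilde D_b)$ for general $b\in Z$. Along $s=0$, the pullback of a form on $P$, viewed as a logarithmic form, lies in the subbundle $\Omega^1_Z$ of rank $\dim Z$.

Choose a holomorphic frame $\omega_1,\dots,\omega_{p_1}$ of $F^2H^2(D_b,\bC)$, for $b\in Z$ near a point $b_0$. Extend the $\omega_j$ to holomorphic functions on $P$ with values in $H^2(D_{b_0},\bC)$, and project them to $\bH_\bC$. They give sections of the canonical extension. Along $s=0$ they lie in $\bar H^{2,0}$, because specialization is a morphism of mixed Hodge structures. They are independent there, because $\omega\cdot\bar\omega>0$ for $\omega\ne0$.

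So $\omega_j\equiv\omega_j'$ modulo $s$, for sections $\omega'_j$ of $\bar H^{2,0}$, and $\nabla\omega_j'\equiv d\omega_j$ modulo $s$ as logarithmic forms. Hence
\[ \theta(v)\cdot\omega_j'=-v\cdot\nabla\omega'_j\in\Omega^1_Z\qquad\text{along }s=0. \]
In other words, in a suitable frame of $\bar H^{0,2}$, at least $p_1$ of the $p$ components of each $\theta(v)$ lie in $\Omega_Z^1$. Each term of our product then has at least $k-(p-p_1)+(p-k)=p_1$ factors in $\Omega^1_Z$. It vanishes by \eqref{eq:strict}.
\end{proof}

\subsection{}\label{sec:shifts}

A {\it shift} is a finite sum $\sigma=\sum\rho_i\sigma_i$, where $\rho_i$ is a smooth real function on $P$ and $\sigma_i$ is a real cohomology class on the total space of the family near the support of $\rho_i$. It gives a smooth section $\sigma^{0,2}$ of $V$ over all of $P$. Call $\sigma$ {\it good} for $(u,k)$ if this section avoids $\Xi_{u,k}$ and is transverse to $\Gamma_{u,k}\to V$.

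There are arbitrarily small shifts which are good for finitely many given $(u,k)$, and which also avoid a given compact subset of $\Xi$. To see this, treat the strata of $P\setminus P^\circ$ in order of increasing dimension. At each stage the remaining bad points form a compact subset of the stratum. Since $H^2(D_b,\bR)$ surjects onto $H^2(\cO_{\tilde D_b})$, they are removed by a general small perturbation, by \eqref{eq:strict}. After this, $\|(\lambda-\sigma)^{0,2}\|$ is bounded below on $\Gamma_{u,k}$ near the boundary. A last perturbation over a compact subset of $P^\circ$ gives transversality.

\begin{proposition}\label{prop:integral}
The integral of $\Theta_u$ over $P^\circ$ converges absolutely, and
\[ \int_{P^\circ}\Theta_u(\tau)=\sum_{k\ge0}I_{u,k}\,q^k. \]
Here $I_{u,k}$ is the signed number of points of $\Gamma_{u,k}$ with $\lambda^{0,2}=\sigma^{0,2}$, for any good shift $\sigma$.
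\end{proposition}

\begin{proof}
For any shift $\sigma$, projected to $\bH$, consider the form $(\sqrt y\,(\lambda-\sigma)^{0,2})^*\Th$. Consider also its transgression forms, of degree $2p-1$, for variations of $y$ and $\sigma$. By the Mathai--Quillen formula, each is a Gaussian in $(\lambda-\sigma)^{0,2}$ times a polynomial expression in $\Omega^*\otimes\bigwedge^*V_\bR$. The differential forms in this expression come from
\[ \nabla(\lambda-\sigma)^{0,2}=-\theta\big((\lambda-\sigma)^{1,1}\big)-\sum\sigma_i^{0,2}d\rho_i, \]
from its conjugate, and from the curvature. The curvature is a multiple of $\sum\theta(v)\wedge\overline{\theta(v)}$, where $v$ runs over a unitary frame of $\bH^{1,1}$.

A form of degree at least $2p-1$ has holomorphic or antiholomorphic degree $p$. So each term contains a product as in Lemma~\ref{lem:decay}, or the conjugate of one. In logarithmic frames it is therefore bounded by $|s_1\cdots s_l|$, times the Gaussian, times a polynomial in $\ell$, $\|\lambda\|$ and $\sqrt y$. The number of lattice points of norm at most $R$ is bounded by a polynomial in $R$ and $\ell$. So the sums over $\lambda$ of the absolute values, in $\Theta_u$ or on a single $\Gamma_{u,k}$, are $O(|s_1\cdots s_l|\,\ell^M)$ for some $M$.

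This bound is integrable. Hence $\Theta_u$ may be integrated term by term. It also shows that Stokes' theorem has no boundary term, as one sees with cutoff functions whose differentials are bounded in logarithmic frames. So
\[ \int_{\Gamma_{u,k}}\big(\sqrt y\,(\lambda-\sigma)^{0,2}\big)^*\Th \]
is independent of $y$ and $\sigma$. Take $\sigma$ good, and let $y\to\infty$. The contribution from near the boundary tends to zero, and the rest concentrates at the finitely many transverse zeros. This gives $I_{u,k}$.

If $k<0$, then $\|\lambda^{0,2}\|^2\ge-k$. The Hodge norm is locally bounded on $V$ by \eqref{eq:fatou}, so there are no zeros for small $\sigma$, and $I_{u,k}=0$.
\end{proof}

\section{Twisted sheaves}\label{sec:twisted}

\subsection{}\label{sec:degree}

Fix a coprime $c$ and $\Delta$. Let $\mathcal N\to P$ be the derived pullback of $[N_n(c,\Delta)/\sT]\to[B/\sT]$. By \eqref{eq:Tvir}, $N_n$ has virtual dimension $n\rho=\dim B-p$. So $\mathcal N$ is projective and quasi-smooth of virtual dimension $0$. The pushforward of $[N_n]^\vir$ to $B$ is a multiple of the $p$-th power of the equivariant parameter, and pullback to $P$ detects this multiple. Therefore
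\begin{equation}\label{eq:degree}
\int_{[N_n(c,\Delta)]^\vir}1=\mathrm{const}\cdot\deg[\mathcal N]^\vir,
\end{equation}
with a constant which does not depend on $c$ or $\Delta$.

We compute this degree by deforming the category of sheaves. A point $\beta\in V_b$ is the restriction of a class $\sum\beta_iz^i\in H^2(X_b,\cO)$. Its exponential $\ee(\beta)$ is a holomorphic $\bC^\times$-gerbe on $X_b$, and we speak of {\it $\beta$-twisted sheaves}. The gerbe is topologically trivialized, so these sheaves have Chern classes, which are locally constant in families. On a smooth $D_b$, the exponential sequence identifies $\beta$-twisted line bundles with integral classes whose $(0,2)$-part is $\beta$.

\subsection{}

\begin{lemma}\label{lem:moduli}
There are an open neighborhood $V'$ of the zero section of $V$ and a derived complex analytic space $\tilde{\mathcal N}$, proper and quasi-smooth over $V'$, whose restriction to the zero section is $\mathcal N$. It is open in the moduli space of triples $(b,\beta,\cG)$, where $\cG$ is a simple pure $\beta$-twisted sheaf with support cycle $D_b$.
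\end{lemma}

\begin{proof}
We first construct convergent versal families, by Kuranishi's method. Resolve a Higgs sheaf $(E,\phi)$ by a two-term complex of vector bundles on $Y$, and represent the $\beta_i$ by Dolbeault forms. Consider the equations
\[ \mathbb A^2=2\pi\sqrt{-1}\,\sum\beta_i\varphi^i,\qquad[\mathbb A,\varphi]=0, \]
for a $\bar\partial$-superconnection $\mathbb A$ and an $L$-valued endomorphism $\varphi$ of total degree $0$. Their non-linear terms are polynomials without derivatives, and they satisfy the Bianchi identities. Their linearization at $\beta=0$ is an elliptic complex which computes $\Ext^*_X(\cG,\cG)$. The implicit function theorem gives a formally versal family of solutions, over the zero locus of a holomorphic map from a neighborhood of the base point in $\Ext^1\times V$ to $\Ext^2$.

Locally on $Y$, write $2\pi\sqrt{-1}\,\beta_i=\bar\partial\beta'_i$. Then $\mathbb A-\sum\beta_i'\varphi^i$ is a flat superconnection which commutes with $\varphi$, so it defines a Higgs sheaf \cite{BR}. On overlaps, these sheaves are glued by exponentials of polynomials in $\varphi$. The result is a family of $\beta$-twisted sheaves on $X$.

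For two sheaves with the same twist, $R\mathcal{H}om$ is an untwisted perfect complex with proper support. So, as for untwisted sheaves, Grauert's theorem shows that isomorphisms are representable, and versality is an open condition by \cite{Flenner}. The versal families therefore form an atlas, and simple twisted sheaves near $\mathcal N$ have an analytic moduli space. It has a derived enhancement with relative tangent complex $(\tau_{\ge1}R\Hom_X(\cG,\cG))[1]$, by the representability theorem of \cite{PY}.

Since $\cG$ has rank $0$, the line bundle $\det\cG$ is untwisted, and it is trivialized off the support. So it extends to the projective completion of $X$, where it is $\cO(r)$. The expansion at infinity of its trivialization is the characteristic polynomial. This defines a morphism to the derived vector space $R\Gamma(\bigoplus_{i=1}^rL^i)$, and we take the derived fiber over the equation of $D_b$. The only higher cohomology in the target is $H^1(L)$. Along $\mathcal N$ it is a direct summand of $\Ext^2$, and $\Ext^3=0$. So the fiber is quasi-smooth near $\mathcal N$.

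Distinct points of $\mathcal N$ with the same support admit no non-zero maps between them, so they have disjoint neighborhoods. As $\mathcal N$ is compact, it has a Hausdorff neighborhood. It is open in the fiber over the zero section, so a smaller neighborhood is proper over some $V'$.
\end{proof}

\subsection{}

Put $u\coloneqq c+\binom r2L$. A rank one torsion-free sheaf on a smooth $D_b$ has the form $\mathcal M\otimes I_W$, for a line bundle $\mathcal M$ and a subscheme $W$ of length $l$. By Riemann--Roch, it has invariants $(c,\Delta)$ exactly when $\pi_*c_1(\mathcal M)=u$ and the projection $\lambda$ of $c_1(\mathcal M)$ lies in $\Gamma_{u,k}$, where
\begin{equation}\label{eq:kl}
k+l=\Delta+\frac{r^3-r}{24}L^2.
\end{equation}
Let $\tilde\Gamma_{u,k}\to\Gamma_{u,k}$ be the covering which records $c_1(\mathcal M)\in H^2(D_b,\bZ)$. Its degree is the order of the torsion subgroup.

\begin{lemma}\label{lem:support}
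The image of $\tilde{\mathcal N}$ over $P\setminus P^\circ$ lies in $\Xi$. After shrinking $V'$, the classical truncation of $\tilde{\mathcal N}$ over $P^\circ$ is the disjoint union, over $k,l\ge0$ satisfying \eqref{eq:kl}, of the relative Hilbert schemes of $l$ points over $\tilde\Gamma_{u,k}\times_VV'$.
\end{lemma}

\begin{proof}
Pull back a $\beta$-twisted sheaf to $\tilde D_j$, where it has some rank $m>0$. Its determinant is an $m\beta$-twisted line bundle, so $m\beta|_{\tilde D_j}$ comes from an integral class. This proves the first claim.

Over $P^\circ$, a flat family of pure sheaves with characteristic polynomial $D_b$ is scheme-theoretically supported on $D_b$. So the truncation of $\tilde{\mathcal N}$ is open in the stated union, and it is closed by properness. We must show that nothing is missing near the zero section. Fix $k$ and $l$. Hilbert schemes are connected, so the missing part lies over an open and closed subset $\Gamma'\subset\tilde\Gamma_{u,k}\times_VV'$.

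The map $\Gamma'\to V'\setminus\Xi_{u,k}$ is finite, so its image is analytic of pure dimension $p$. The closed set $\Xi_{u,k}$ has zero $(2p-1)$-dimensional measure, by Lemma~\ref{lem:boundary} and \eqref{eq:small}. By Shiffman's theorem \cite{Shiffman}, the closure of the image is analytic in $V'$.\footnote{Compare Schnell's extension of the locus of Hodge classes \cite{Schnell}.} Suppose that this closure meets the zero section. Then there is a holomorphic disc $\bD$ in it, centered on the zero section, whose puncture $\bD^*$ lies over $P^\circ$. After a finite base change, $\bD^*$ lifts to $\Gamma'$, and the family of surfaces has a semistable model $\mathcal Y\to\bD$.

The lift is a monodromy invariant integral class. It extends to a rational class on $\mathcal Y$ by the local invariant cycle theorem. The obstruction to an integral extension lies in $H_3(\mathcal Y_0,\bZ)$, which is torsion-free because $H^4(\mathcal Y_0,\bZ)$ is. So the class extends integrally. Its image in $H^2(\mathcal Y,\cO)$ is the pullback of $\beta$, since this holds over $\bD^*$ and the second direct image of $\cO_{\mathcal Y}$ is locally free. Hence it is the class of a twisted line bundle on $\mathcal Y$.

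Tensor this line bundle with the ideal of $l$ disjoint sections, and push it forward to $X\times\bD$. We get a flat family of twisted sheaves, whose central fiber is untwisted. We may make the central fiber pure, by taking the direct image across the support of its lower-dimensional torsion.

Now apply Langton's elementary modifications to the central fiber. If they did not terminate, the family would have a formal flat quotient of rank strictly between $0$ and $r$ over $Y$. The equation of the spectral surface would then factor over the formal disc. This is impossible, because reducible equations form a closed subvariety and the surfaces over $\bD^*$ are irreducible. So we may assume that the central fiber is stable, and hence lies in $\mathcal N$. The nearby fibers then lie in $\tilde{\mathcal N}$, which contradicts the definition of $\Gamma'$.
\end{proof}

\subsection{}

\begin{proof}[Proof of Proposition~\ref{prop:large}]
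Let $\mathcal P$ be the pushforward to $V'$ of the structure sheaf of $\tilde{\mathcal N}$. It is a perfect complex. By base change and virtual Riemann--Roch, its restriction to the zero section has Euler characteristic $\deg[\mathcal N]^\vir$.

Choose a small shift $\sigma$ as in \S\ref{sec:shifts}, which is good for the finitely many $k$ in \eqref{eq:kl}. By Lemma~\ref{lem:support}, we may assume that $\sigma^{0,2}$ avoids the support of $\mathcal P$ over $P\setminus P^\circ$. This section is homotopic to the zero section. So we may compute the Euler characteristic from the class $(\sigma^{0,2})^*\mathcal P$ in topological K-theory, which is supported at finitely many points. Each point of $\tilde\Gamma_{u,k}$ with $\lambda^{0,2}=\sigma^{0,2}$ contributes its sign, times the rank of $\mathcal P$ along the corresponding branch.

Near such a point, the truncation of $\tilde{\mathcal N}$ is smooth of dimension $p+2l$, and the virtual dimension is $p$. So there is an obstruction bundle of rank $2l$. Let $\mathsf N=\pi^*L^r$ be the normal bundle of $D$. By adjunction, the obstruction bundle restricts on $\Hilb^l(D)$ to the class $R\Gamma(\mathsf N)-R\Hom_D(I_W,I_W\otimes\mathsf N)$. The rank of $\mathcal P$ along the branch is the Euler number of this bundle. By Carlsson and Okounkov \cite{CO}, these numbers have generating series
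\[ \prod_{j\ge1}(1-q^j)^{-e'},\qquad e'=e(D)+\mathsf N\cdot(\mathsf N-K_D)=e(D)+r^2nK\cdot F. \]
Computing $e(D)$ by adjunction gives $e'=r(e+nK\cdot F)+(r^3-r)L^2$. Combining this with \eqref{eq:degree}, \eqref{eq:kl} and Proposition~\ref{prop:integral}, we obtain
\begin{equation}\label{eq:final-theta}
Z_{n,c}=\mathrm{const}\cdot(-1)^{(r-1)c^2}\,\eta^{-e(D)}\int_{P^\circ}\Theta_{c+\binom r2L}.
\end{equation}

The right hand side makes sense for all $c$, and it is weakly holomorphic and modular of weight $-e/2$. It remains to compare the signs in \eqref{eq:KM} and \eqref{eq:S}. Riemann--Roch gives
\[ p\equiv r-1+\binom{r+1}3K^2\pmod 2. \]
If $r$ is odd, then $p$ is even and $\binom r2L\in r\Lambda$, so there is nothing to check. If $r$ is even, then $p\equiv1+\frac r2K^2$ modulo $2$, and $\binom r2L\equiv\frac r2K$ modulo $r\Lambda$. The shift by $\frac r2K$ multiplies $\ee(-c\cdot c'/r)$ by $(-1)^{c^2+c'^2+rK^2/2}$. Together with the sign in \eqref{eq:final-theta}, this gives \eqref{eq:S}.
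\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\subsection{}

\begin{proposition}\label{prop:zero}
There is a vector of meromorphic modular forms, indexed by $\Lambda/r\Lambda$ and satisfying \eqref{eq:S}, whose coprime entries are the $h_{r,c}(F)$.
\end{proposition}

\begin{proof}
For coprime $c$, the sequence $\eta^eZ_{n,c}$ is reversible by Corollary~\ref{cor:recurrence}. By Proposition~\ref{prop:large}, its terms for $n\gg0$ are modular functions, so they are algebraic over the field $\bC(j)\subset\bK$. The coefficients of a recurrence solve a linear system whose entries are terms of the sequence. So the tail satisfies a recurrence with coefficients algebraic over $\bC(j)$.

Multiply its characteristic polynomial by the conjugate polynomials, and take the product over all coprime $c$. This gives a polynomial $R$ over $\bC(j)$ which, applied to the shift operator, annihilates all the tails. We may divide $R$ by a power of the variable, so that $R(0)\ne0$. Applied to the whole sequence $Z_{n,c}$, it gives a reversible sequence which is eventually zero, and so is identically zero.

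Running the recurrence $R$ backwards, we find $f_i\in\bC(j)$ and $n_i\gg0$, independent of $c$, such that
\[ h_{r,c}(F)=Z_{0,c}=\sum_if_i\,Z_{n_i,c}. \]
The same combination of the vectors in Proposition~\ref{prop:large} satisfies \eqref{eq:S}.
\end{proof}

\subsection{}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use induction on $r$, for all surfaces at once. For $r=1$ the moduli spaces are unions of Hilbert schemes of points, and $h_{1,c}$ is a constant multiple of $\eta^{-e}$. So let $r\ge2$, and let $Y\to S$ be as in \S\ref{sec:pencil}, with $N=H^2$ exceptional curves.

Let $\bK_0\subset\bK$ be the subfield of series which converge and extend meromorphically to the upper half plane. By \S\ref{sec:reference}, the class of $h_{r,c}(J)$ in $\bK/\bK_0$ is independent of $J$. So we may apply Proposition~\ref{prop:blowup} one point at a time, to get
\[ h^Y_{r,\,c+\sum l_jC_j}\equiv h^S_{r,c}\prod_j\mathsf b_{r,l_j}\pmod{\bK_0}. \]
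The class $c+C_1$ is coprime, since $H$ is divisible by $r$. For this class, the left hand side lies in $\bK_0$ by Lemma~\ref{lem:limit} and Proposition~\ref{prop:zero}. Hence $h^S_{r,c}\in\bK_0$. This holds for every $S$, and proves the first assertion.

The completions of rank $r$ are now functions. Let $\mathsf D^S_c$ be the left hand side of \eqref{eq:S} minus the right hand side. It is independent of $J$, by Proposition~\ref{prop:independent}. Poisson summation for the $A_{r-1}$ lattice gives
\[ \mathsf b_{r,l}(-1/\tau)=(r\tau/i)^{-1/2}\sum_{l'\bmod r}\ee(ll'/r)\,\mathsf b_{r,l'}(\tau). \]
So Lemma~\ref{lem:blowup-hat}, again applied one point at a time, shows that
\[ \mathsf D^Y_{c+\sum l_jC_j}(\tau)=\mathsf D^S_c(\tau)\prod_j\mathsf b_{r,l_j}(-1/\tau). \]

Consider the combination $\sum_{k\bmod r}\ee(k/r)\,\mathsf D^Y_{c+C_1+kF}$. The classes $c+C_1+kF$ are coprime, and the sum over $k$ restricts the sum in \eqref{eq:S} to classes with $c'\cdot F\equiv1$ modulo $r$. So the combination involves only coprime classes. Evaluate it at $J_s$ and let $s\to\infty$. It vanishes by Lemma~\ref{lem:limit} and Proposition~\ref{prop:zero}. Since $F=H-\sum C_j$, this means that
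\[ \mathsf D^S_c(\tau)\cdot\Big(\sum_{k\bmod r}\ee(k/r)\,\mathsf b_{r,1-k}\,\mathsf b_{r,-k}^{\,N-1}\Big)(-1/\tau)=0. \]
For $0\le l<r$, the series $\eta^r\mathsf b_{r,l}$ has order $l(r-l)/2r$ in $q$. As $N\ge3$, the term $k=0$ has strictly smaller order than the others, so the second factor is not identically zero. Therefore $\mathsf D_c^S=0$.
\end{proof}

\begin{small}
\begin{thebibliography}{AMSS}
\bibitem[Ale]{Alexandrov} S.~Alexandrov, {\it Rank $N$ Vafa--Witten invariants, modularity and blow-up}, arXiv:2006.10074.
\bibitem[AC]{AC} S.~Alexandrov and A.~Chattopadhyaya, {\it Remarks on Vafa--Witten theory, or how to sit on a wall}, arXiv:2608.25007.
\bibitem[AMP]{AMP} S.~Alexandrov, J.~Manschot and B.~Pioline, {\it S-duality and refined BPS indices}, arXiv:1910.03098.
\bibitem[AMSS]{AMSS} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann and C.~Su, {\it Shadows of characteristic cycles, Verma modules, and positivity of Chern--Schwartz--MacPherson classes of Schubert cells}, Duke Math. J. 172 (2023).
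\bibitem[AKL]{AKL} N.~Arbesfeld, M.~Kool and T.~Laarakker, {\it Vafa--Witten invariants from wall-crossing for framed sheaves}, arXiv:2602.07898.
\bibitem[Beh]{Behrend} K.~Behrend, {\it Donaldson--Thomas type invariants via microlocal geometry}, Ann. of Math. 170 (2009).
\bibitem[BR]{BR} A.~Bondal and A.~Rosly, {\it Coherent sheaves, Chern classes, and superconnections on compact complex-analytic manifolds}, arXiv:2211.11112.
\bibitem[Bor]{Borcherds} R.~Borcherds, {\it Automorphic forms with singularities on Grassmannians}, Invent. Math. 132 (1998).
\bibitem[Bra]{Branchereau} R.~Branchereau, {\it The Kudla--Millson form via the Mathai--Quillen formalism}, Canad. J. Math. 76 (2024).
\bibitem[BD]{BD} C.~Brav and T.~Dyckerhoff, {\it Relative Calabi--Yau structures II}, Selecta Math. 27 (2021).
\bibitem[CO]{CO} E.~Carlsson and A.~Okounkov, {\it Exts and vertex operators}, Duke Math. J. 161 (2012).
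\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan and W.~Schmid, {\it Degeneration of Hodge structures}, Ann. of Math. 123 (1986).
\bibitem[Cor]{Cornalba} M.~Cornalba, {\it Una osservazione sulla topologia dei rivestimenti ciclici di variet\`a algebriche}, Boll. Un. Mat. Ital. A 18 (1981).
\bibitem[FT]{FT} S.~Feyzbakhsh and R.~Thomas, {\it Curve counting and S-duality}, arXiv:2007.03037.
\bibitem[Fle]{Flenner} H.~Flenner, {\it Ein Kriterium f\"ur die Offenheit der Versalit\"at}, Math. Z. 178 (1981).
\bibitem[Gar]{Garcia} L.~Garcia, {\it Superconnections, theta series, and period domains}, Adv. Math. 329 (2018).
\bibitem[GS]{GS} A.~Gholampour and A.~Sheshmani, {\it Donaldson--Thomas invariants of 2-dimensional sheaves inside threefolds and modular forms}, arXiv:1309.0050.
\bibitem[G\"ot]{Goettsche} L.~G\"ottsche, {\it Theta functions and Hodge numbers of moduli spaces of sheaves on rational surfaces}, Comm. Math. Phys. 206 (1999).
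\bibitem[Joy]{Joyce} D.~Joyce, {\it Configurations in abelian categories IV}, Adv. Math. 217 (2008).
\bibitem[JS]{JS} D.~Joyce and Y.~Song, {\it A theory of generalized Donaldson--Thomas invariants}, Mem. Amer. Math. Soc. 217 (2012).
\bibitem[Kly]{Klyachko} A.~Klyachko, {\it Moduli of vector bundles and numbers of classes}, Funct. Anal. Appl. 25 (1991).
\bibitem[KM]{KM} S.~Kudla and J.~Millson, {\it The theta correspondence and harmonic forms I}, Math. Ann. 274 (1986).
\bibitem[Kuh]{Kuhn} N.~Kuhn, {\it Degenerations of sheaves on fibered surfaces}, arXiv:2305.19984.
\bibitem[LW]{LW} J.~Li and B.~Wu, {\it Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).
\bibitem[Liu]{Liu} H.~Liu, {\it Semistable refined Vafa--Witten invariants}, arXiv preprint (2023).
\bibitem[Man]{Manschot} J.~Manschot, {\it Vafa--Witten theory and iterated integrals of modular forms}, arXiv:1709.10098.
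\bibitem[MM]{MM} J.~Manschot and G.~Moore, {\it Topological correlators of $SU(2)$, $\mathcal N=2^*$ on four-manifolds}, arXiv:2104.06492.
\bibitem[Nes]{Nesterov} D.~Nesterov, {\it Enumerative mirror symmetry for moduli spaces of Higgs bundles and S-duality}, arXiv:2302.08379.
\bibitem[Oko]{Okounkov} A.~Okounkov, {\it Lectures on K-theoretic computations in enumerative geometry}, arXiv:1512.07363.
\bibitem[PY]{PY} M.~Porta and T.~Y.~Yu, {\it Representability theorem in derived analytic geometry}, arXiv:1704.01683.
\bibitem[Sch]{Schnell} C.~Schnell, {\it The extended locus of Hodge classes}, arXiv:1401.7303.
\bibitem[She]{Sheshmani} A.~Sheshmani, {\it Surface sheaves on Calabi--Yau threefolds II}, arXiv:2611.26217.
\bibitem[Shi]{Shiffman} B.~Shiffman, {\it On the removal of singularities of analytic sets}, Michigan Math. J. 15 (1968).
\bibitem[Sie]{Siebert} B.~Siebert, {\it Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in Frobenius manifolds, Vieweg (2004).
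\bibitem[TT1]{TT1} Y.~Tanaka and R.~Thomas, {\it Vafa--Witten invariants for projective surfaces I: stable case}, J. Algebraic Geom. 29 (2020).
\bibitem[TT2]{TT2} Y.~Tanaka and R.~Thomas, {\it Vafa--Witten invariants for projective surfaces II: semistable case}, Pure Appl. Math. Q. 13 (2017).
\bibitem[Tho]{Thomas} R.~Thomas, {\it Equivariant K-theory and refined Vafa--Witten invariants}, Comm. Math. Phys. 378 (2020).
\bibitem[To1]{Toda} Y.~Toda, {\it Flops and the S-duality conjecture}, Duke Math. J. 164 (2015), arXiv:1311.7476.
\bibitem[To2]{TodaHall} Y.~Toda, {\it Hall algebras in the derived category and higher-rank DT invariants}, Algebr. Geom. 7 (2020).
\bibitem[VW]{VW} C.~Vafa and E.~Witten, {\it A strong coupling test of S-duality}, Nuclear Phys. B 431 (1994).
\bibitem[Yos]{Yoshioka} K.~Yoshioka, {\it The Betti numbers of the moduli space of stable sheaves of rank 2 on $\bP^2$}, J. Reine Angew. Math. 453 (1994).
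\bibitem[Zag]{Zagier} D.~Zagier, {\it Nombres de classes et formes modulaires de poids 3/2}, C. R. Acad. Sci. Paris 281 (1975).
\end{thebibliography}
\end{small}

\end{document}
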